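\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\A}{{\bf A}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\uu}{{\mathfrak u}}
\newcommand{\Ik}{{\rm Ik}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1.}}

\begin{document}

\title{On the Hodge classes attached to the Ikeda lift for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a CM extension of a totally real field $F,$ and $V$ an anisotropic Hermitian space of dimension $2m$ over $K$ which is split at every finite place and has signature $(2a_w,2b_w)$ at each real place $w.$ The Shimura variety $X$ of $U(V)$ has dimension $4d,$ where $d=\sum_w a_wb_w.$ The automorphic representations having the parameter of the Hermitian Ikeda lift contribute to the cohomology of $X$ between the degrees $2d$ and $6d,$ and the two extreme pieces consist of Hodge classes. We prove the Hodge conjecture and the Tate conjecture for the piece of degree $6d,$ for all $m$ and at every level. It follows that the classes in the piece of degree $2d$ are motivated, absolute Hodge, and Tate classes.
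\end{abstract}

\maketitle

\section{Introduction}
A basic problem on lifts of modular forms is to understand them in terms of the geometry of the varieties on which they live. Ikeda \cite{Ik} lifted an elliptic modular form $f$ to a Hermitian modular form $I_m(f)$ for $U(m,m).$ Katsurada \cite{Kat} expressed the Petersson norm of $I_m(f)$ by adjoint $L$-values, and deduced that it is an algebraic multiple of $\langle f,f\rangle^m$ when the weight of $f$ is at least $m+1.$ (See \cite{Hi} for periods over totally real fields.) Relations of this kind are expected to come from algebraic cycles. In fact the non-holomorphic companions of the Ikeda lift give Hodge classes on unitary Shimura varieties, and one can ask directly whether these classes are algebraic.

There are several results on the Hodge conjecture for such varieties. Bergeron, Millson and M{\oe}glin \cite{BMM} proved it for ball quotients away from the middle degrees, by means of the cycles of Kudla and Millson \cite{KM}. In signature $(p,q)$ they treat the refined Hodge types on which $SU(q)$ acts trivially, in a range where all classes are theta lifts from smaller unitary groups. The classes attached to the Ikeda lift are not of these types, and are orthogonal to all Kudla-Millson cycles. For $m=2$ they were studied by Ichino and Prasanna \cite{IP}, who used the isogeny between $SU(2,2)$ and $SO(4,2).$ In this paper we treat an arbitrary $m.$

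Let $V$ be an anisotropic Hermitian space of dimension $2m$ over a CM field, split at every finite place, with signatures $(2a_w,2b_w).$ Put $d=\sum_w a_wb_w,$ and let $X$ be a Shimura variety for $U(V).$ The Ikeda part of $H^i(X,\Q)$ vanishes unless $2d\le i\le 6d.$ Our main result (Theorems 2.1 and 2.2) is the following:

\medskip
{\it Every class in the Ikeda part of $H^{6d}(X,\Q)$ is algebraic. It is a rational combination of the Shimura subvarieties attached to subspaces of $V$ with signatures $(a_w,b_w).$}
\medskip

For $d=1$ the algebraicity follows from the theorems of Lefschetz. For $d\ge2$ it is new, as far as we know. We also obtain algebraic classes in the Ikeda part in every codimension between $2d$ and $3d,$ and show that the Hodge classes of degree $2d$ are absolute Hodge classes (Theorem 2.3). We do not prove that the latter classes are themselves algebraic.

The method is to lift to the group $U(m,m),$ which has the same rank as $U(V).$ In equal rank we are free to twist by a character, and a suitable twist removes all obstructions to the lifting. In Section 3, we describe the Ikeda part of the cohomology. In Section 4, we show that a Fourier coefficient of a non-zero theta lift gives a non-zero period along a decomposition $V=W_1\bot W_2$ into halves (cf. Theorem 4.1). Section 5 contains the local computations. The main point there is that no non-zero linear form on the archimedean representation which is invariant under $U(a,b)\times U(a,b)$ vanishes on the cohomological vector (cf. Propositions 5.2.1 and 5.2.2). In Section 6, we choose the twist and prove the theorems.

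The passage from Fourier coefficients of theta lifts to cycles goes back to \cite{KM}. The cycles attached to indefinite subspaces, which we use, were studied by Shi \cite{Shi}, who showed that their classes are Fourier coefficients of a theta series. Subvarieties of signature $(a,b)$ in a variety of signature $(2a,2b)$ also appear in a speculation in the introduction of \cite{IP}. Sun \cite{Sun} constructed invariant linear forms which do not vanish on cohomological vectors; we need the complementary statement that every invariant form has this property.

We use Mok's classification \cite{Mo}, directly in Section 3 and through the local Langlands correspondence in Section 5.3. The results which were assumed in \cite{Mo} have been supplied in the preprints \cite{AGIKMS} and \cite{HD}.

\bigskip
{\bf Notation.} Let $F$ be a totally real field, $K$ a totally imaginary quadratic extension of $F,$ and $\eta$ the corresponding quadratic character. We denote by $\A$ and $\A_K$ the adele rings of $F$ and $K,$ by $\A_f$ the finite part of $\A,$ and by $x\mapsto\overline x$ or by $c$ the conjugation of $K/F.$ The letter $w$ stands for a real place of $F.$ For a group $G$ over $F$ put $[G]=G(F)\backslash G(\A)$ and $G_\infty=\prod_wG(F_w).$ German letters denote complexified Lie algebras. We write $S_e$ for the irreducible representation of $SL_2$ of dimension $e,$ and ${\bf S}_\alpha$ for the Schur functor of a partition $\alpha.$ A character $\chi$ of $\A_K^\times/K^\times\A^\times$ defines an automorphic character $\hat\chi$ of any unitary group by $\hat\chi(g)=\chi(z),$ where $\det g=z/\overline z.$ We use the same notation locally.

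\section{Hodge classes attached to the Ikeda lift}
Let $V$ be a Hermitian space of dimension $2m$ over $K.$ Throughout the paper we assume the following.

\medskip\noindent
(V1) At each real place $w$ the signature of $V$ is of the form $(2a_w,2b_w).$ The space $V$ is definite at some real place, and $d=\sum_wa_wb_w$ is positive.

\noindent
(V2) At each finite place, $V$ is a sum of $m$ hyperbolic planes.
\medskip

\noindent
By the product formula, such a space with given signatures exists if and only if $m[F:\Q]$ is even. The group $G=U(V)$ is anisotropic, and is isomorphic to $U(m,m)$ at all finite places. Let $D$ be the product over $w$ of the spaces of maximal negative subspaces of $V_w.$ For a neat open compact subgroup $\KK_f$ of $G(\A_f)$ put
$$X=G(F)\backslash D\times G(\A_f)/\KK_f.$$
This is a smooth projective variety of dimension $4d.$ If $V$ has signature $(m,m)$ at one place and is definite at the others, then $D$ is the Hermitian upper half-space of degree $m.$ Let $\LL\in H^2(X,\Q)$ be the class of the canonical bundle. It is ample, and is represented by an invariant K\"ahler form.

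Let $\KK$ be a maximal compact subgroup of $G_\infty.$ By Matsushima's formula we have
$$H^i(X,\C)=\bigoplus_\pi H^i(\g,\KK;\pi_\infty)\otimes\pi_f^{\KK_f},$$
where $\pi$ runs over the irreducible summands of $L^2([G]).$ Each $\pi$ has an Arthur parameter
$$\Psi=\boxplus_i\ \tau_i\boxtimes S_{e_i},\qquad \sum_in_ie_i=2m,$$
where $\tau_i$ is a conjugate self-dual cuspidal representation of $GL_{n_i}(\A_K)$ (cf. [\cite{CZ}, Theorem 2.1]). This means that at almost all places the base change of $\pi$ has the Satake parameter of the sum of the $\tau_i|\det|^{(e_i+1)/2-j}$ with $1\le j\le e_i.$

We say that $\pi$ is {\it of Ikeda type} if $\Psi=\tau\boxtimes S_m,$ where $\tau$ is a cuspidal representation of $GL_2(\A_K)$ or a sum of two Hecke characters. The lift $I_m(f)$ has a parameter of this form, with $\tau$ the base change of $f$ up to a twist. We denote by $H^i_\Ik(X,\C)$ the contribution of the representations of Ikeda type. In Proposition 3.2 we will see that it is the complexification of a subspace $H^i_\Ik(X,\Q)$ of $H^i(X,\Q),$ that it vanishes unless $2d\le i\le6d,$ and that
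$$H^{2d}_\Ik(X,\C)\subset H^{d,d}(X),\qquad H^{6d}_\Ik(X,\C)\subset H^{3d,3d}(X).$$
Both spaces are non-zero if $\KK_f$ is small enough.

We call an orthogonal decomposition $V=W_1\bot W_2$ {\it balanced} if $W_1,$ and hence $W_2,$ has signature $(a_w,b_w)$ at every $w.$ Let $D_i$ be the symmetric domain of $G_i=U(W_i).$ It has dimension $d,$ and we have $D_1\times D_2\subset D.$ Fix $z_2\in D_2.$ For $g\in G(\A_f)$ let
$$Y(W_1,g)\quad\text{and}\quad Z(W_1,g)$$
be the images in $X$ of $D_1\times D_2\times\{g\}$ and of $D_1\times\{z_2\}\times\{g\},$ respectively. They are closed subvarieties of dimensions $2d$ and $d.$ We can now state our main result.

\head{Theorem 2.1} {\it Let $\omega$ be a non-zero element of $H^{2d}_\Ik(X,\C).$ Then there exist a balanced decomposition $V=W_1\bot W_2$ and $g\in G(\A_f)$ such that
$$\int_{Z(W_1,g)}\omega\ne0\qquad\text{and}\qquad\int_{Y(W_1,g)}\omega\wedge\LL^d\ne0.$$}

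By duality we obtain the following:

\head{Theorem 2.2} {\it The Hodge conjecture holds for $H^{6d}_\Ik(X,\Q).$ More precisely, let $\gamma$ be any element of this space.

\noindent
{\rm (1)} The class $\gamma$ is a rational combination of the classes $[Z(W_1,g)].$

\noindent
{\rm (2)} We have $\gamma=\LL^d\wedge\gamma',$ where $\gamma'\in H^{4d}_\Ik(X,\Q)$ is a rational combination of the classes $[Y(W_1,g)].$}

\bigskip
In particular, every system of Hecke eigenvalues in $H^{2d}_\Ik(X,\C)$ occurs in the span of the algebraic classes of codimension $r,$ for each $r$ with $2d\le r\le3d.$ The variety $X$ has a model over a number field, and we define the Ikeda part of its $\ell$-adic cohomology by the comparison isomorphism.

\head{Theorem 2.3} {\it {\rm (1)} For every prime $\ell,$ the space $H^{6d}_\Ik(X_{\overline\Q},\Q_\ell(3d))$ is spanned by classes of algebraic cycles over $\overline\Q.$ Thus the Tate conjecture holds for it.

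\noindent
{\rm (2)} Every class in $H^{2d}_\Ik(X,\Q(d))$ is motivated in the sense of Andr\'e \cite{An}, and hence is an absolute Hodge class. Its $\ell$-adic realizations are fixed by an open subgroup of the Galois group. It is algebraic if $X$ satisfies the Lefschetz standard conjecture.}

\head{Remark} The condition (V2) is essential for our computation of root numbers in Section 5.3. The spaces which are used in \cite{IP} to realize the Jacquet-Langlands correspondence between non-isomorphic quaternion algebras do not satisfy it, and we make no claim about them.

\section{The Ikeda part of the cohomology}
We first define the archimedean representation. Fix $w,$ and write $(a,b)$ for $(a_w,b_w).$ Write $V_w=W\otimes\C^2,$ where $W=W^+\bot W^-$ has signature $(a,b)$ and $\C^2$ has an orthonormal basis $\epsilon_1,\epsilon_2.$ We take
$$\KK_w=U(W^+\otimes\C^2)\times U(W^-\otimes\C^2)=U(2a)\times U(2b).$$
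The non-compact part of $\g_w={\rm End}(W)\otimes M_2(\C)$ is
$$\p=\p_W\otimes M_2(\C),\qquad \p_W={\rm Hom}(W^-,W^+)\oplus{\rm Hom}(W^+,W^-).$$
Put $W'=W\otimes(\epsilon_1+\epsilon_2)$ and $W''=W\otimes(\epsilon_1-\epsilon_2),$ and let $\q$ be the stabilizer of $W'$ in $\g_w.$ It is stable under the Cartan involution, its Levi group is $U(a,b)\times U(a,b),$ and its nilradical $\uu$ satisfies
\begin{equation}\tag{3.1}
\uu\cap\p=\p_W\otimes\nu,\qquad\nu=\frac12\begin{pmatrix}1&-1\\1&-1\end{pmatrix}.
\end{equation}
Let $A_w=A_\q$ be the representation of Vogan and Zuckerman \cite{VZ}. It is self-dual, and it is trivial if $ab=0.$ Its cohomology begins in degree $2ab,$ where it has dimension one and type $(ab,ab).$ Put $A=\bigotimes_wA_w.$

We need the following consequence of the endoscopic classification.

\head{Proposition 3.1} {\it {\rm (1)} Let $\pi$ contribute to $H^*(X,\C),$ and let $\boxplus_i\tau_i\boxtimes S_{e_i}$ be its parameter. Then at each $w$ this parameter has the infinitesimal character of the trivial representation, and $\pi_w\cong A_{\q'},$ where the Levi group $\prod_jU(p_j,q_j)$ of $\q'$ is made up of $n_i$ factors of size $e_i$ for each $i.$

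\noindent
{\rm (2)} Let $\tau$ be a conjugate self-dual cuspidal representation of $GL_2(\A_K)$ with parameter $(z/|z|)^m\oplus(z/|z|)^{-m}$ at every infinite place. Then some $\pi$ with parameter $\tau\boxtimes S_m$ satisfies $\pi_\infty\cong A.$}

\begin{proof}
This is a standard argument (cf. [\cite{Mo}, Section 10], \cite{Ta}), which we recall. Fix the infinitesimal character and the Hecke eigenvalues at almost all places. By the stabilization of the trace formula \cite{Ar} and the stable multiplicity formula [\cite{Mo}, Theorem 5.1.2], the corresponding part of the trace of a test function $f$ on $L^2([G])$ is a linear combination of products $\prod_vf_v^{G'}(\Psi'_v).$ Here $G'$ is an elliptic endoscopic group, and $\Psi'$ is a parameter of $G'$ lying over $\Psi.$

At a real place, $\Psi_w$ has the given regular integral infinitesimal character, and so is a parameter of Adams and Johnson \cite{AJ}. By \cite{AMR} and \cite{MR}, the distribution $f_w^{G'}(\Psi_w')$ is a sum, with signs, of the characters of the representations $A_{\q'}$ described in (1). Thus (1) follows from the linear independence of characters.

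In (2), the sign of $\tau$ is $(-1)^m,$ as is seen at an infinite place. Hence $\tau\boxtimes S_m$ is a simple parameter for the quasi-split form of $G,$ and only this endoscopic group contributes. The local distributions at finite places are non-zero because $G$ is quasi-split there, and $A_w$ occurs in the distribution at $w.$ This proves (2).
\end{proof}

In particular, if $\pi$ is of Ikeda type and contributes to the cohomology, then
\begin{equation}\tag{3.2}
\tau_w=(z/|z|)^m\oplus(z/|z|)^{-m}\quad\text{for all }w.
\end{equation}

\head{Proposition 3.2} {\it {\rm (1)} There is a Hecke operator $e_\Ik$ with rational coefficients which acts as the identity on $H^*_\Ik(X,\C)$ and as zero on the other summands of Matsushima's formula.

\noindent
{\rm (2)} We have $H^i_\Ik(X,\C)=0$ unless $2d\le i\le6d.$ The space $H^{2d}_\Ik(X,\C)$ is exactly the contribution to $H^{2d}(X,\C)$ of the $\pi$ with $\pi_\infty\cong A.$ It has type $(d,d),$ and $\LL^{2d}$ maps it isomorphically onto $H^{6d}_\Ik(X,\C).$

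\noindent
{\rm (3)} We have $H^{2d}_\Ik(X,\C)\ne0$ if $\KK_f$ is small enough.}

\begin{proof}
(1) For almost all places $v$ split in $K,$ the representation $\pi_v$ of $GL_{2m}(F_v)$ is irreducibly induced from a character of a parabolic subgroup with $n_i$ blocks of size $e_i$ (cf. \cite{Tad}). The block sizes are determined by $\pi_v$ (cf. \cite{Ze}), and do not change when $\pi_v$ is conjugated by an automorphism of $\C.$ They are $(m,m)$ exactly when $\pi$ is of Ikeda type.

The spherical Hecke algebra over $\Q$ at these places acts semisimply on $H^*(X,\C).$ By the above, its characters coming from representations of Ikeda type form an ${\rm Aut}(\C)$-stable set, disjoint from the set of the other characters. This gives $e_\Ik.$

(2) Let $\pi$ be of Ikeda type and contribute to the cohomology. By Proposition 3.1, the Levi group for $\pi_w$ is $U(a+t,b-t)\times U(a-t,b+t)$ with an integer $t.$ The cohomology of $\pi_w$ begins in degree
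$$4ab-(a+t)(b-t)-(a-t)(b+t)=2ab+2t^2.$$
Hence $\pi$ does not contribute below the degree $2d,$ and contributes in this degree only if $\pi_\infty\cong A.$

Conversely suppose that $\pi_\infty\cong A,$ and take $w$ with $ab>0.$ Then $A_\q\cong A_{\q'}$ with $\q'$ as in Proposition 3.1. Conjugate $\q'$ so that it contains the same Borel subalgebra of ${\rm Lie}(\KK_w)$ as $\q.$ By comparing the lowest $\KK_w$-types, we see that the roots in $\uu\cap\p$ and those in $\uu'\cap\p$ have the same sum. Pairing this sum with the elements of the Cartan subalgebra which define $\q$ and $\q',$ we get the two inclusions between $\uu\cap\p$ and $\uu'\cap\p.$ Thus the two Levi groups have the same non-compact roots, and the Levi group of $\q'$ is $U(a,b)\times U(a,b).$ Hence $\pi$ is of Ikeda type. The remaining assertions follow from the hard Lefschetz theorem, since $\LL$ commutes with the Hecke operators.

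(3) Apply (2) of Proposition 3.1 to the base change of a Hilbert newform of parallel weight $m+1$ and central character $\eta^{m+1}$ without complex multiplication by $K.$ Such forms exist at large level.
\end{proof}

Thus $H^{2d}_\Ik(X,\C)$ is a whole summand of the refined Hodge decomposition. If there is only one indefinite place, it is the space $H^{\lambda,\lambda}$ of \cite{BMM}, where $\lambda$ is the rectangle with $a$ rows and $b$ columns.

\section{Reduction to local computations}
We consider the theta correspondence between $G$ and the quasi-split groups $U(r,r),$ with respect to a fixed non-trivial character $\psi$ of $F\backslash\A.$ All spaces have even dimension, and we take the splitting characters to be trivial. The Weil representation for $U(m,m)$ is realized on the Schwartz functions $\varphi$ on $V(\A)^m.$ An element $g\in G(\A)$ sends $\varphi(x)$ to $\varphi(g^{-1}x).$ An element $R$ of determinant one in the Siegel Levi subgroup $GL_m(\A_K)$ sends it to $\varphi(xR).$ The unipotent element attached to a Hermitian matrix $B$ multiplies it by $\psi({\rm tr}(B\,(x,x))),$ where $(x,x)$ is the Gram matrix.

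We use the following consequence of the Rallis inner product formula (Yamana [\cite{Ya}, Theorem 10.1]).

\medskip
{\it Let $\sigma$ be an irreducible automorphic representation of $G(\A)$ whose theta lifts to $U(r,r)$ vanish for $r<m.$ Suppose that every $\sigma_v$ has a non-zero local theta lift to $U(m,m),$ and that the complete standard $L$-function $L(s,\sigma)$ does not vanish at $s=1/2.$ Then the theta lift of $\sigma$ to $U(m,m)$ is non-zero.}
\medskip

The local factors of $L(s,\sigma)$ have no zeros. Hence the condition on $L(s,\sigma)$ holds if some partial $L$-function of $\sigma$ is holomorphic and non-zero at $s=1/2.$

\head{Theorem 4.1} {\it Let $\sigma\subset L^2([G])$ be irreducible with $\sigma_\infty\cong A.$ Suppose that

{\rm (i)} $\sigma_v$ has a non-zero theta lift to $U(m,m)$ for every non-split finite place $v;$

{\rm (ii)} some partial standard $L$-function of $\sigma$ is holomorphic and non-zero at $s=1/2.$

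\noindent
Then there is a balanced decomposition $V=W_1\bot W_2$ such that the linear form
$$P(\Phi)=\int_{[G_1]}\Phi(h)\,dh$$
on the smooth vectors of $\sigma$ is non-zero and invariant under $G_{1,\infty}\times G_{2,\infty}.$}

\begin{proof}
At a split place the local theta lift of $\sigma_v$ is non-zero, and is $\sigma_v$ or its contragredient according to the normalization (cf. \cite{Mi}). At a definite place $\sigma_w$ is trivial, and its lift is non-zero. At an indefinite place we apply Lemma 5.1.3 below. It shows that the lift to $U(m,m)$ is non-zero, and that the lifts to $U(r,r)$ with $r<m$ vanish. Hence the global theta lift $\theta(\sigma)$ to $U(m,m)$ is non-zero, and it is cuspidal by the tower property.

The $T$-th Fourier coefficient at the identity of the lift of $\Phi$ by $\varphi$ is
$$c_T(\varphi,\Phi)=\int_{[G]}\Phi(g)\sum_{x\in V^m,\ (x,x)=T}\varphi(g^{-1}x)\,dg.$$
Choose a Hermitian matrix $T$ such that $c_T\ne0,$ and $x\in V^m$ with $(x,x)=T.$ Let $W_2$ be the span of the components of $x,$ and put $W_1=W_2^\perp$ and $G_i=U(W_i).$ Since $V$ is anisotropic, we have $V=W_1\bot W_2,$ and the linear relations among the components of $x$ are determined by $T.$ By Witt's theorem the sum runs over a single $G(F)$-orbit. Therefore
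\begin{equation}\tag{4.1}
c_T(\varphi,\Phi)=\int_{G_1(\A)\backslash G(\A)}\varphi(g^{-1}x)P(g\Phi)\,dg,
\end{equation}
and $P\ne0.$

Let $(a',b')$ be the signature of $W_1$ at an indefinite place $w.$ Choose $\KK_w$ compatible with the decomposition of $V_w.$ Then $P$ is non-zero on some $\KK_w$-type of $A_w,$ which thus contains a non-zero vector fixed by $U(a')\times U(b').$ By Lemma 5.1.2 we have $a'\le a_w$ and $b'\le b_w.$ On the other hand $a'+b'=\dim W_1\ge m.$ Hence the decomposition is balanced, and $T$ is non-degenerate.

It remains to prove the invariance under $G_{2,\infty}.$ By Proposition 3.2 and its proof, we can choose a split place $v$ such that $\sigma_v$ is induced from a character of the parabolic subgroup of type $(m,m).$ The same is then true of its local theta lift $\theta(\sigma_v).$ As a representation of $U(m,m)(F_v)\cong GL_{2m}(F_v),$ the space $\theta(\sigma)$ is a sum of quotients of the full local theta lift. They have finite length and are unitarizable, since they consist of cusp forms. By Howe duality, $\theta(\sigma)$ is therefore a sum of copies of $\theta(\sigma_v).$

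Consider the Jacquet module of $\theta(\sigma_v)$ for the Siegel unipotent radical, twisted by the character $\psi({\rm tr}(TB)).$ Since $T$ is non-degenerate, only the open Bruhat cell contributes to it, and it has dimension one. Hence $SU(T)(F_v)\cong SL_m(F_v)$ acts trivially on it.

Let $h\in SU(W_2)(F_v),$ and write $hx=xR$ with $R\in SU(T)(F_v).$ We have just shown that $c_T(\varphi,\Phi)$ does not change when $R$ is applied to $\varphi.$ As $h$ centralizes $G_1,$ the substitution $g\mapsto hg$ in (4.1) gives
$$\int_{G_1(\A)\backslash G(\A)}\varphi(g^{-1}x)\{P(hg\Phi)-P(g\Phi)\}\,dg=0.$$
The orbit $G(\A)x$ is the closed set defined by $(y,y)=T.$ Thus every smooth compactly supported function on it is the restriction of some $\varphi,$ and we get $P(h\Phi)=P(\Phi).$

The elements $h\in G_2(\A)$ with $P\circ h=P$ form a closed subgroup. It contains $G_2(F)$ and $SU(W_2)(F_v),$ and so contains $SU(W_2)(\A)$ by strong approximation. Finally, at a real place the scalar $z$ on $W_2$ is the product of the scalar $z$ on $V$ and the scalar $z^{-1}$ on $W_1.$ The former acts trivially on $A_w,$ and the latter preserves $P.$ Since $G_2(F_w)$ is generated by its center and $SU(W_2)(F_w),$ the assertion follows.
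\end{proof}

\section{Local computations}

\subsection{The $\KK$-types of $A_w$}\

\medskip
Fix $w$ with $a,b\ge1,$ and keep the notation of Section 3. In what follows $\alpha$ and $\beta$ run over the partitions with at most $\min(a,b)$ parts, completed by zeros. Let $E_{\alpha,\beta}$ be the irreducible representation of $U(2a)\times U(2b)$ whose highest weights on the two factors are
\begin{gather*}
(b+\alpha_1,\dots,b+\alpha_a,\,-b-\beta_a,\dots,-b-\beta_1),\\
(a+\beta_1,\dots,a+\beta_b,\,-a-\alpha_b,\dots,-a-\alpha_1).
\end{gather*}

\head{Lemma 5.1.1} {\it We have $A_w=\bigoplus_{\alpha,\beta}E_{\alpha,\beta}$ as a representation of $\KK_w.$}

\begin{proof}
We have $\uu\cap\p={\rm Hom}(W''^-,W'^+)\oplus{\rm Hom}(W''^+,W'^-).$ The sum $\mu$ of its weights is the highest weight of $E_{0,0}.$ By Cauchy's formula,
$$S(\uu\cap\p)=\bigoplus_{\alpha,\beta}{\bf S}_\alpha(W'^+)\otimes{\bf S}_\alpha(W''^-)^*\otimes{\bf S}_\beta(W'^-)\otimes{\bf S}_\beta(W''^+)^*.$$
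Adding $\mu$ to the highest weight of the summand for $(\alpha,\beta),$ we obtain the weight displayed before the lemma. It is dominant for $\KK_w.$ Hence this summand contributes exactly $E_{\alpha,\beta}$ to Blattner's formula (cf. [\cite{KV}, Chapter V]).
\end{proof}

\head{Lemma 5.1.2} {\it If $A_w$ has a non-zero vector fixed by a standard subgroup $U(a')\times U(b')$ of $\KK_w,$ then $a'\le a$ and $b'\le b.$}

\begin{proof}
By the interlacing rule, a representation of $U(n)$ with highest weight $\lambda$ can have a non-zero $U(k)$-fixed vector only if $\lambda_k\ge0.$ The weights of $E_{\alpha,\beta}$ have negative entries from the $(a+1)$-th and the $(b+1)$-th on, respectively.
\end{proof}

In particular $A$ has no non-zero linear form invariant under the unitary group of the orthogonal complement of a totally positive subspace. This is the reason why the Ikeda part is orthogonal to the Kudla-Millson cycles.

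\head{Lemma 5.1.3} {\it The theta lift of $A_w$ to $U(m,m)$ is non-zero, and its lift to $U(r,r)$ is zero for $r<m.$}

\begin{proof}
Suppose that the lift to $U(r,s)$ is non-zero, where $r+s$ is even, and put $t=(r-s)/2.$ By \cite{Ho}, some $E_{\alpha,\beta}$ occurs in the space of joint harmonics. Subtract $(t,\dots,t;-t,\dots,-t)$ from its highest weight. Let $x_+,x_-$ be the numbers of positive and negative entries of the result on $U(2a),$ and $y_+,y_-$ those on $U(2b).$ By [\cite{Pa}, Lemma 1.4.5], occurrence in the joint harmonics means that
$$x_++y_-\le r,\qquad x_-+y_+\le s.$$
If $t\ge0,$ then $x_-\ge a$ and $y_+\ge b,$ so that $r\ge s\ge m.$ If $t\le0,$ then $x_+\ge a$ and $y_-\ge b,$ so that $s\ge r\ge m.$ This proves the second assertion. By [\cite{Pa}, Theorem 0.1], every irreducible representation of $U(2a,2b)$ has a non-zero lift to some $U(r,s)$ with $r+s=2m.$ For $A_w$ this group must be $U(m,m).$
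\end{proof}

\subsection{Invariant linear forms and the cohomological vector}\

\medskip
Let $V=W_1\bot W_2$ be balanced, and put $H=G_1\times G_2.$ At each $w$ we choose the identification $V_w=W\otimes\C^2$ so that $W_{i,w}=W\otimes\epsilon_i.$ Put $\KK_i=\KK\cap G_{i,\infty}$ and $\KK_H=\KK_1\times\KK_2.$ The non-compact part $\p_i$ of the Lie algebra of $G_{i,\infty}$ is the sum over $w$ of the spaces $\p_W\otimes E_{ii},$ where $E_{ii}$ is a diagonal matrix unit.

\head{Proposition 5.2.1} {\it The lowest $\KK$-type of $A$ contains a non-zero $\KK_H$-fixed vector $v_0,$ which is unique up to a scalar. Every non-zero $(\h,\KK_H)$-invariant linear form on $A$ is non-zero on $v_0.$}

\begin{proof}
We will show that
\begin{equation}\tag{5.1}
A^{\KK_H}\subset\C v_0+\h A.
\end{equation}
This implies the second assertion, because an invariant form is determined by its values on $A^{\KK_H}.$ Both (5.1) and the first assertion pass to tensor products. So we work at one place $w$ with $a,b\ge1,$ and omit it from the notation.

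By the Cartan-Helgason theorem, an irreducible representation of $U(2n)$ has a non-zero vector fixed by $U(n)\times U(n)$ if and only if its highest weight has the form $(\lambda_1,\dots,\lambda_n,-\lambda_n,\dots,-\lambda_1),$ and the vector is then unique up to a scalar. Hence $E_{\alpha,\beta}^{\KK_H}$ has dimension one if $\alpha=\beta,$ and is zero otherwise. This gives $v_0\in E_{0,0}.$

Put
$$M_k=\bigoplus_{|\alpha|+|\beta|\le k}E_{\alpha,\beta},\qquad N_k={\mathcal U}_k(\g)E_{0,0},$$
where ${\mathcal U}_k(\g)$ is the usual filtration of the enveloping algebra. A highest weight in $\p\otimes E_{\alpha,\beta}$ differs from that of $E_{\alpha,\beta}$ by a non-compact root, and such a root changes one entry on $U(2a)$ by $\pm1.$ It follows that $\g M_k\subset M_{k+1},$ and so $N_k\subset M_k.$ Hence the symmetrization map gives a linear map
\begin{equation}\tag{5.2}
S^{\le k}(\p_1)^{\KK_1}\longrightarrow M_k^{\KK_H},\qquad s\longmapsto{\rm sym}(s)v_0.
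\end{equation}
Both sides have dimension $\#\{\alpha\mid2|\alpha|\le k\},$ the left side by Cauchy's formula. Thus, if (5.2) is injective for all $k,$ it is bijective, and (5.1) follows.

Suppose that ${\rm sym}(s)v_0=0$ with $s\ne0,$ and let $s'$ be the homogeneous part of $s$ of the highest degree. The graded module $N=\bigoplus_kN_k/N_{k-1}$ is a $\KK_\C$-equivariant $S(\p)$-module generated by $E_{0,0},$ and we have $s'v_0=0$ in $N.$ Identify $S(\p)$ with the polynomial functions on $\p$ by the trace form. The support of $N$ is the associated variety of $A_\q,$ which is $\KK_\C\cdot(\uu\cap\p)$ (cf. [\cite{Ko}, Lemma 2.7]). Here it does not matter whether we use $\uu$ or its opposite, since they are conjugate by $1\otimes{\rm diag}(1,-1)\in\KK.$

Let $x\in\uu\cap\p.$ The fiber $N(x)$ of $N$ at $x$ is non-zero, and is spanned by the image of $E_{0,0}.$ The translates of $v_0$ span $E_{0,0}.$ Hence the image of $k^{-1}v_0$ in $N(x)$ is non-zero for all $k$ in a non-empty Zariski open subset of the connected group $\KK_\C.$ For such $k$ the image of $v_0$ in $N(kx)$ is non-zero, and therefore $s'(kx)=0.$ By continuity we get $s'(x)=0.$

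Thus $s'$ vanishes on $\uu\cap\p.$ But $s'$ belongs to $S(\p_1),$ and by (3.1) the trace form pairs $\p_1$ perfectly with $\uu\cap\p,$ since
$${\rm tr}((y\otimes E_{11})(y'\otimes\nu))=\tfrac12{\rm tr}(yy').$$
Hence $s'=0,$ a contradiction.
\end{proof}

Now let $\p$ and $\uu$ denote the direct sums over all $w.$ Let $c_A$ be a generator of the line
$$H^{2d}(\g,\KK;A)={\rm Hom}_\KK(\wedge^{2d}\p,A).$$
Let $\kappa_i\in\wedge^2\p_i$ be the bivector dual to the restriction of the K\"ahler form to $D_i.$

\head{Proposition 5.2.2} {\it The vectors $c_A(\kappa_1^d)$ and $c_A((\kappa_1+\kappa_2)^d)$ are non-zero multiples of $v_0.$}

\begin{proof}
The line $\wedge^{2d}(\uu\cap\p)$ is the highest weight line of a copy of the lowest $\KK$-type of $A$ in $\wedge^{2d}\p,$ and $c_A$ is the orthogonal projection to this copy (cf. \cite{VZ}). The two vectors are therefore multiples of $v_0,$ being fixed by $\KK_H.$ To show that they are non-zero, it suffices to show that $\kappa_1^d$ and $(\kappa_1+\kappa_2)^d$ have non-zero images under the orthogonal projection $\p\to\uu\cap\p.$

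At each place this projection sends $y\otimes E_{11}$ to $\frac12y\otimes\nu,$ and $y\otimes E_{22}$ to $-\frac12y\otimes\nu.$ The bivectors $\kappa_1$ and $\kappa_2$ come from the same non-degenerate bivector on $\bigoplus_w\p_W.$ Hence both are sent to $\kappa/4,$ where $\kappa$ is a non-degenerate bivector on the space $\uu\cap\p$ of dimension $2d.$ Since $\kappa^d\ne0,$ the assertion follows.
\end{proof}

\subsection{Root numbers at finite places}\

\medskip
Let $v$ be a finite place which does not split in $K,$ and $\psi'$ a non-trivial character of $K_v/F_v.$ Let $\sigma$ be an irreducible representation of $G(F_v).$ Its $L$-parameter $\phi_\sigma$ is a conjugate symplectic representation of dimension $2m$ of the Weil-Deligne group of $K_v.$ As $V_v$ is split, the theta dichotomy (cf. \cite{HKS}, [\cite{GI}, Theorem 4.1]) says the following:

\medskip
{\it The theta lift of $\sigma$ to $U(m,m)$ is non-zero if and only if $\varepsilon(1/2,\phi_\sigma,\psi')=1.$}

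\head{Lemma 5.3.1} {\it Let $\pi$ be an irreducible representation of $G(F_v),$ and $\chi$ a character of $K_v^\times/F_v^\times.$ Then $\pi\otimes\hat\chi$ has a non-zero theta lift to $U(m,m)$ in each of the following cases:

{\rm (1)} $K_v/F_v$ and $\pi$ are unramified;

{\rm (2)} the conductor of $\chi$ is larger than a bound depending only on $\pi.$}

\begin{proof}
The parameter of $\pi\otimes\hat\chi$ is $\phi_\pi\otimes\chi.$ In the case (1), $\phi_\pi$ factors through the Siegel Levi subgroup. Thus $\phi_\pi\otimes\chi$ has the form $\rho\oplus(\rho^c)^\vee,$ and its root number is $1$ by [\cite{GGP}, Proposition 5.1].

In the case (2), let ${\mathfrak P}$ be the maximal ideal of $K_v,$ and ${\mathfrak P}^n$ the conductor of $\chi.$ Take $u\in K_v^\times$ such that $\chi(1+x)=\psi'(ux)$ for $x\in{\mathfrak P}^{\lceil n/2\rceil}.$ For large $n$ we have, by [\cite{De}, Lemme 4.16],
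$$\varepsilon(1/2,\phi_\pi\otimes\chi,\psi')=\det\phi_\pi(u)^{-1}\,\varepsilon(1/2,\chi,\psi')^{2m}.$$
The last factor is $1,$ because $\varepsilon(1/2,\chi,\psi')=\pm1$ by [\cite{GGP}, Proposition 5.1]. For $x\in{\mathfrak P}^{\lceil n/2\rceil}$ we have
$$\psi'(\overline ux)=\psi'(u\overline x)^{-1}=\chi(1+\overline x)^{-1}=\chi(1+x)=\psi'(ux).$$
Hence $\overline u/u\in1+{\mathfrak P}^{\lfloor n/2\rfloor}.$ Thus the ratio of $u$ to the element $(u+\overline u)/2$ of $F_v$ tends to $1$ as $n\to\infty.$ The character $\det\phi_\pi$ is trivial on $F_v^\times,$ since $\phi_\pi$ is conjugate symplectic of even dimension. Therefore $\det\phi_\pi(u)=1$ for large $n.$
\end{proof}

\section{Proof of the main theorem}
We first construct the twisting character. For odd $m$ we use the argument of Burger and Sarnak \cite{BS}, in the form given by Prasad \cite{Pr}.

\head{Lemma 6.1} {\it Let $\tau\boxtimes S_m$ be the parameter of an automorphic representation $\pi$ of $G(\A)$ with $\pi_\infty\cong A,$ and let $S$ be a finite set of finite places of $F.$ Then there exists a character $\chi$ of $\A_K^\times/K^\times\A^\times$ which is trivial at infinity, has arbitrarily large conductor at all places above $S,$ and satisfies $L(1/2,\tau\otimes\chi)\ne0$ if $m$ is odd.}

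\begin{proof}
Let $C$ be the product of the maximal compact subgroups of $K_v^\times/F_v^\times,$ where $v$ runs over $S$ and the real places. It embeds in the compact group $\A_K^\times/K^\times\A^\times.$ Take a character $\chi_0$ of $C$ which is trivial at infinity and has the required conductors. If $m$ is even, any extension $\chi$ of $\chi_0$ will do.

Let $m$ be odd, so that $[F:\Q]$ is even. The central character of $\tau$ is conjugate self-dual, and is trivial at infinity by (3.2). Hence it is trivial on $\A^\times,$ and equals $\xi/\xi^c$ for a unitary Hecke character $\xi$ of $K.$ Each $\xi_w$ is trivial on the unit circle. The representation $\tau\otimes\xi^{-1}$ is invariant under $c,$ and so is the base change of an automorphic representation $\tau_0$ of $GL_2(\A).$ By (3.2), $\tau_0$ is a discrete series of weight $m+1$ at every real place, and in particular is cuspidal. The product of its central character and $\xi|_{\A^\times}$ is trivial on norms, and is trivial at $-1\in F_w^\times$ because $m+1$ is even. Thus this product is trivial.

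Let $B$ be the quaternion algebra over $F$ ramified exactly at the real places. Embed $K$ in $B,$ and let $\tau_B$ be the Jacquet-Langlands transfer of $\tau_0$ to $B^\times.$ Then $\tau_B$ contains a non-zero vector $\Phi$ on which the inverse image of $C$ in $\prod_{v\in S,\,v|\infty}K_v^\times$ acts by $(\xi\chi_0)^{-1}.$ Indeed, at a real place the representation has odd dimension $m,$ and contains the weight zero. At a non-split $v\in S$ it contains every sufficiently ramified character of $K_v^\times$ extending its central character (cf. \cite{Tu}, \cite{Sa}). At a split $v\in S$ the vector is given by a function supported on the units in the Kirillov model.

By weak approximation, $\Phi$ is non-zero at some element whose components in $S$ and at infinity are trivial. Translating by this element, we may assume that $\Phi(1)\ne0.$ Then $\Phi\xi$ is a non-zero function on $\A_K^\times/K^\times\A^\times,$ and
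$$\int_{\A_K^\times/K^\times\A^\times}\Phi(t)\xi(t)\chi(t)\,dt\ne0$$
for some character $\chi,$ which necessarily extends $\chi_0.$ By Waldspurger's theorem \cite{Wa}, the non-vanishing of this integral implies $L(1/2,\tau\otimes\chi)\ne0.$
\end{proof}

\head{Proposition 6.2} {\it Let $\pi\subset L^2([G])$ be irreducible with $\pi_\infty\cong A.$ Then there is a character $\chi$ of $\A_K^\times/K^\times\A^\times,$ trivial at infinity, such that $\sigma=\pi\otimes\hat\chi$ satisfies the assumptions of Theorem 4.1.}

\begin{proof}
By Proposition 3.2 the parameter of $\pi$ has the form $\tau\boxtimes S_m.$ Take $S$ so large that, at the finite places outside $S,$ the extension $K/F$ and the representations $\pi$ and $\tau$ are unramified and $\pi_v$ is given by the parameter. Choose $\chi$ by Lemma 6.1. We take its conductors so large that (2) of Lemma 5.3.1 applies at the non-split places in $S,$ and that the local $L$-factors of $\tau\otimes\chi$ above $S$ are $1.$ Then the condition (i) holds by Lemma 5.3.1.

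Let $S'$ consist of $S,$ the real places, and the places where $\chi$ is ramified. All local factors of $\tau\otimes\chi$ at the finite places above $S'$ are $1.$ By (3.2), its complete $L$-function is therefore
$$\Lambda(s)=\Gamma_\C(s+m/2)^{2[F:\Q]}L^{S'}(s,\tau\otimes\chi),\qquad\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s).$$
The function $\Lambda(s)$ is entire, since $\tau$ is either cuspidal or a sum of characters which are non-trivial on the unit circles. By \cite{JS} and the functional equation, it does not vanish for ${\rm Re}(s)\ge1$ or ${\rm Re}(s)\le0.$ Now we have
$$L^{S'}(s+1/2,\sigma)=\prod_{j=1}^mL^{S'}(s+j-m/2,\tau\otimes\chi)=\prod_{j=1}^m\frac{\Lambda(s+j-m/2)}{\Gamma_\C(s+j)^{2[F:\Q]}}.$$
If $m$ is even, the numbers $j-m/2$ are integers. If $m$ is odd, the only one of them in the critical strip is $1/2,$ and $\Lambda(1/2)\ne0$ by the choice of $\chi.$ In either case the right-hand side is holomorphic and non-zero at $s=0.$ This is the condition (ii).
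\end{proof}

\head{Proof of Theorem 2.1}
Let $V=W_1\bot W_2$ be balanced. Take the base point of $D$ in $D_1\times\{z_2\},$ and use the notation of Section 5.2. By Proposition 3.2, the harmonic form in a class $\omega\in H^{2d}_\Ik(X,\C)$ is $\iota\circ c_A$ for a $(\g,\KK)$-map $\iota:A\to C^\infty([G]/\KK_f).$ Put $\Phi_\omega=\iota(v_0).$ For $g\in G(\A_f)$ put $\varGamma_i=G_i(F)\cap g\KK_fg^{-1},$ and for $h_2\in G_{2,\infty}$ put
$$J(\omega,g,h_2)=\int_{\varGamma_1\backslash G_{1,\infty}}\Phi_\omega(h_1h_2g)\,dh_1.$$
Up to non-zero constants, the restriction of $\omega$ to $D_1\times\{h_2z_2\}$ is $\omega(\kappa_1^d)$ times the volume form, and that of $\omega\wedge\LL^d$ to $D_1\times D_2$ is $\omega((\kappa_1+\kappa_2)^d)$ times the volume form. By Proposition 5.2.2, $J(\omega,g,h_2)$ is therefore a fixed non-zero multiple of the integral of $\omega$ over $\varGamma_1\backslash D_1\times\{h_2z_2\}.$ It does not depend on $h_2,$ since $\omega$ is closed. Integrating over $h_2\in\varGamma_2\backslash G_{2,\infty}$ for the second equality, we obtain
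\begin{equation}\tag{6.1}
\int_{Z(W_1,g)}\omega=C_1J(\omega,g,1),\qquad\int_{Y(W_1,g)}\omega\wedge\LL^d=C_2J(\omega,g,1)
\end{equation}
with non-zero constants $C_1$ and $C_2.$ Thus it suffices to treat the cycles $Z(W_1,g).$

In the direct limit of the spaces $H^{2d}_\Ik(X,\C)$ over all levels, the classes whose integrals over all $Z(W_1,g)$ vanish form a $G(\A_f)$-submodule. Suppose that it is non-zero. As the limit is semisimple, the submodule then contains all classes coming from some irreducible $\pi\subset L^2([G])$ with $\pi_\infty\cong A.$

By Proposition 6.2 and Theorem 4.1, there are a character $\chi$ trivial at infinity and a balanced decomposition such that
$$P_\chi(\Phi)=\int_{[G_1]}\Phi(h)\hat\chi(h)\,dh$$
is a non-zero linear form on $\pi$ invariant under $H_\infty.$ Choose $\Phi_f\in\pi_f$ such that $P_\chi$ is non-zero on $A\otimes\Phi_f.$ By Proposition 5.2.1 we have $P_\chi(v_0\otimes\Phi_f)\ne0.$

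Take $\KK_f$ so small that it fixes $\Phi_f$ and $\hat\chi,$ and let $\omega$ be the class $c_A\otimes\Phi_f.$ Then $\Phi_\omega=v_0\otimes\Phi_f.$ The space $[G_1]$ is a finite union of orbits of $G_{1,\infty}(\KK_f\cap G_1(\A_f)),$ and $\hat\chi$ is constant on each of them. Hence $P_\chi(\Phi_\omega)$ is a finite linear combination of the numbers $J(\omega,g,1)$ with $g\in G_1(\A_f).$ They all vanish by (6.1), which is a contradiction. \qed

\head{Proof of Theorem 2.2}
The contragredient of a representation of Ikeda type is again of Ikeda type. Hence Poincar\'e duality pairs $H^{2d}_\Ik(X,\Q)$ perfectly with $H^{6d}_\Ik(X,\Q),$ and trivially with the kernel of $e_\Ik.$ By Theorem 2.1, the classes $e_\Ik[Z(W_1,g)]$ therefore span $H^{6d}_\Ik(X,\Q),$ and so do the classes $\LL^d\wedge e_\Ik[Y(W_1,g)].$

A Hecke correspondence sends $Z(W_1,g)$ to a sum of cycles $Z(W_1,g'),$ and $Y(W_1,g)$ to a sum of cycles $Y(W_1,g').$ Since $e_\Ik$ is a rational combination of Hecke correspondences, both assertions follow. \qed

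\head{Proof of Theorem 2.3}
The Shimura subvarieties $Y(W_1,g)$ and the canonical bundle are defined over $\overline\Q.$ Thus (1) follows from (2) of Theorem 2.2 and the comparison isomorphism.

Let $\omega\in H^{2d}_\Ik(X,\Q(d)).$ Then $\LL^{2d}\wedge\omega$ is the class of an algebraic cycle defined over a number field, and $\omega$ is its image under the inverse of the hard Lefschetz isomorphism. Hence $\omega$ is motivated, and motivated classes are absolute Hodge classes by \cite{An}. The hard Lefschetz isomorphism commutes with the Galois action, and its inverse is algebraic under the Lefschetz standard conjecture. This proves (2). \qed

\end{document}
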